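\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}
\usepackage{natbib}
\usepackage[shortlabels]{enumitem}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vect}{vec}

\begin{document}

\title{\Large A Necessary and Sufficient Condition for Uniform Normal Inference\\ in Multidimensional Regression with Interactive Fixed-Effects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

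\begin{abstract}
This paper determines when conventional inference on slope coefficients is possible in arrays with three or more dimensions whose interactive fixed-effects have arbitrary strength. The fixed-effects consist of blocks of loadings and a core. A uniformly standard normal $t$-statistic with a parametric standard error exists if and only if, in the best such parametrisation, the product of the two largest block sizes is of smaller order than the sample size. With sub-Gaussian errors this holds for every shape of the array and every multilinear rank. For bounded ranks, moments of order greater than four suffice, and the condition says that at least three dimensions diverge. The estimator allows heteroskedasticity and correlation in all dimensions. It uses only upper bounds on the ranks, no sample split, and no model for how the fixed-effects enter the regressors. A version that runs in quasi-polynomial time is also given.
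\end{abstract}

{\small\textbf{\textit{Keywords---}} Multidimensional panel data; weak factors; uniform inference}

\section{Introduction}

Trade flows are recorded by exporter, importer and year, and retail sales by product, store and week. An unobserved shock in data of this kind can load unevenly on every index and move the regressors along with the outcome. \citet{freeman} accounts for such shocks with the model
\begin{align}\label{eqn:intro}
Y_{ijt}=X_{ijt}'\beta+\sum_{\ell=1}^L\lambda_{i\ell}\delta_{j\ell}\gamma_{t\ell}+\varepsilon_{ijt},
\end{align}
and its analogue for an $N_1\times\dots\times N_d$ array with $N=\prod_nN_n$ cells. The main result there, Theorem 3, shows that a weighted-within estimator is asymptotically normal at rate $\sqrt N$ under heteroskedasticity and correlation.

That theorem takes the multilinear rank as known and bounded, and all factors as strong. It assumes that the conditional mean of the regressors is estimated with error $o_p(N^{-1/4})$, and that the nuisance estimates are independent of the noise, which calls for a sample split. It also requires $N_n\lesssim N/N_n$ in each dimension. The strength condition is the hardest to dispense with. A component common to $X$ and $Y$ with squared norm of order $\sqrt N$ accounts for a vanishing share of their variance, yet it shifts least squares on the scale of a standard error.

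This paper makes three contributions. The first is an estimator that is asymptotically normal at rate $\sqrt N$ with none of these conditions (Theorem~\ref{thm:main}). The rate condition that replaces them is
\begin{align}\label{eqn:introcond}
pq/N\to0,
\end{align}
where $p\ge q$ are the sizes of the two largest blocks of parameters in the fixed-effects. In \eqref{eqn:intro} with bounded $L$ this reads $\min\{N_1,N_2,N_3\}\to\infty$, with no restriction on relative rates. The estimator is equivalent to the infeasible estimator of \citet{freeman} whenever the conditional mean of the regressors has low-rank approximations, however slowly these converge (Corollary~\ref{cor:oracle}).

The second contribution is the converse (Theorem~\ref{thm:converse}). For every shape and every multilinear rank, if \eqref{eqn:introcond} fails in all of the parametrisations defined in Section~\ref{sect:rate}, then no estimator has a uniformly standard normal $t$-statistic with a standard error of order $N^{-1/2}$. The third concerns computation. For bounded ranks and dimensions that are not extremely short, the same first-order behaviour is attained in quasi-polynomial time (Theorem~\ref{thm:comp}).

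To see why two blocks appear in \eqref{eqn:introcond}, take $L=1$ and $N_1\ge N_2\ge N_3$. An estimator $N^{-1}\sum W_{ijt}Y_{ijt}$, with weights built from $X$, has bias
\begin{align*}
\frac1N\sum_i\lambda_i\Big(\sum_{j,t}W_{ijt}\delta_j\gamma_t\Big).
\end{align*}
Given $\delta$ and $\gamma$, this involves a single known linear combination of the long vector $\lambda$. It is therefore enough to control the noise uniformly over $\delta$ and $\gamma$, which costs a factor $\sqrt{N_2}$. Suitable weights keep the vector in brackets at length about $\sqrt{N_1}$ for all unit $\delta,\gamma$. The remaining error is about $\sqrt{N_1N_2}/N$, or $N_3^{-1/2}$ standard errors, whether or not any factor can be estimated.

In two dimensions, \citet{bai} develops least squares inference under strong factors, and \citet{mw} allow the number of factors to be overstated. The closest method to the one here is that of \citet{awz}. They allow factors of any strength, reach the parametric rate for proportional dimensions, and widen the confidence interval by a bound on the bias. Choosing weights by a convex program and applying them after subtracting an estimate of the fixed-effects is their idea, which in turn follows \citet{jm}. What is new here is the criterion used to fit the fixed-effects, which leaves the largest block free. \citet{zhu} gives lower bounds for two-dimensional panels with weak factors. \citet{fk} obtain normal limits from orthogonal moments under nonparametric two-way heterogeneity, and \citet{cf} do so for weak factors above a detection threshold. The converse below uses the second moment method for spiked tensors, as in \citet{pwb}.

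Section~\ref{sect:model} sets out the model and the rate condition. Section~\ref{sect:est} contains the estimator and the two main theorems. Section~\ref{sect:disc} covers special cases, standard errors and computation, and Section~\ref{sect:conc} concludes. Proofs are in the appendices.

\section{Model}\label{sect:model}

Let $d\ge3$ and $K$ be fixed. The data are tensors $Y,X_1,\dots,X_K\in\R^{N_1\times\dots\times N_d}$ with
\begin{align}\label{eqn:model}
Y=X\cdot\beta^0+\A+\varepsilon,\qquad X_k=\Gamma_k+\eta_k,
\end{align}
where $X\cdot\beta=\sum_kX_k\beta_k$. The fixed-effects $\A$ and the means $\Gamma_k$ are non-random, so random effects are handled by conditioning on them. No relation between $\Gamma_k$ and $\A$ is specified.

Everything in \eqref{eqn:model} may change with the sample size. Limits are taken along an arbitrary sequence of models that satisfy the assumptions with the same constants. All results are therefore uniform over those models.

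\subsection{Notation and preliminaries}

The flattening $T_{(n)}$ is the $N_n\times(N/N_n)$ matrix that has dimension $n$ of $T$ as its row index, and $T\times_nH$ is defined by $(T\times_nH)_{(n)}=HT_{(n)}$. Tensors are identified with vectors in $\R^N$, with inner product $\ip{\cdot}{\cdot}$, Euclidean norm $\|\cdot\|_F$ and maximum norm $\|\cdot\|_\infty$. Cells are indexed by $i,j$. For matrices, $\|\cdot\|$ is the spectral norm.

The only restriction on the fixed-effects is
\begin{align*}
\A\in\T(\mathbf r):=\{T:\operatorname{rank}T_{(n)}\le r_n\text{ for }n=1,\dots,d\},
\end{align*}
for upper bounds $r_n\ge1$ chosen by the analyst. Without loss of generality $r_n\le N_n$ and $r_n\le\prod_{n'\ne n}r_{n'}$, since the ranks of any tensor satisfy both inequalities. Model \eqref{eqn:intro} is covered by $r_n=\min\{L,N_n\}$.

Fix a constant $M\geq1$. A random tensor is a \emph{linear process of order $\nu$} if it equals $B\xi$, where $\xi$ is a finite or countable collection of independent mean zero variables with $\E|\xi_j|^\nu\le M$, and the absolute row and column sums of the non-random matrix $B$ are at most $M$. This implies $\|B\|\le M$. The matrix $B$ is unknown and need not respect any ordering of the cells.

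\subsection{The rate condition}\label{sect:rate}

Let $J$ be a non-empty set of dimensions. If only the rank bounds in $J$ are used, $\A$ is described by a loading matrix for each $n\in J$ and by one core tensor. These blocks have sizes
\begin{align}\label{eqn:blocks}
m_n=N_nr_n\quad(n\in J),\qquad g_J=\prod_{n\in J}r_n\prod_{n\notin J}N_n .
\end{align}
Let $p_J\ge q_J$ be the two largest of these $|J|+1$ numbers, and define
\begin{align}\label{eqn:kappa}
\kappa_J=\sqrt{p_Jq_J/N},\qquad\kappa_*=\min_J\kappa_J .
\end{align}
The condition shown to be necessary and sufficient is $\kappa_*\to0$. The minimum is needed because it can pay to ignore a rank bound that is close to vacuous.

The estimator is defined for a given $J$, normally a minimiser. Write $p,q,\kappa$ for $p_J,q_J,\kappa_J$, and note that $1/N\le p/N\le\kappa^2$. Let $\T_c$ be the set of tensors with $\operatorname{rank}T_{(n)}\le cr_n$ for all $n\in J$, and define the norm
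\begin{align*}
\|W\|_\circ=\sup\{\ip WT:T\in\T_4,\ \|T\|_F\le1\}.
\end{align*}

\section{Estimation}\label{sect:est}

Section~\ref{sect:weights} builds weights from the regressors alone. Section~\ref{sect:md} fits the fixed-effects in a seminorm determined by those weights. Section~\ref{sect:dist} gives the limit distribution and Section~\ref{sect:nec} the converse.

\subsection{Balancing weights}\label{sect:weights}

Put $h=1/\log(e+1/\kappa)$. For each $k$, let $W_k$ solve the strictly convex program
\begin{align}\label{eqn:weights}
\min_W\ \frac{\|W\|_F^2}N+h^2\Big(\frac{\|W\|_\circ^2}p+\|W\|_\infty^2\Big)
\quad\text{subject to}\quad\frac{\ip W{X_l}}N=1\{k=l\},\quad l\le K .
\end{align}
Set $W_k=0$ if the constraints cannot be met.

\begin{assumption}[Regressors]\label{ass:X}~
\begin{enumerate}[(i).]
\item $\|\Gamma_k\|_F^2\le MN$ for each $k$.
\item The $\eta_k=B_k\zeta$ are linear processes of order $4$ in common innovations $\zeta$.
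\item The matrix $\Omega$ with entries $N^{-1}\E\ip{\eta_k}{\eta_l}$ has smallest eigenvalue at least $1/M$.
\end{enumerate}
\end{assumption}

Assumption~\ref{ass:X} asks that the regressors contain some idiosyncratic variation. The means $\Gamma_k$ may have full rank and may be impossible to estimate.

\begin{proposition}[Size of the weights]\label{prop:weights}
Let Assumption~\ref{ass:X} hold and $\kappa\to0$. Then \eqref{eqn:weights} is feasible with probability approaching one, and
\begin{align*}
N^{-1}\|W_k\|_F^2\le(\Omega^{-1})_{kk}+o_p(1),\qquad\|W_k\|_\circ=O_p(\sqrt p/h),\qquad\|W_k\|_\infty=O_p(1/h).
\end{align*}
\end{proposition}

\subsection{Minimum distance estimator}\label{sect:md}

To each $\Delta\in\T_2$ attach the orthogonal projection $\Pi_\Delta$ on the linear space obtained by varying the largest block of $\Delta$ and holding the others fixed. There are two cases.
\begin{enumerate}[(a).]
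\item If $p=g_J$, then $\Pi_\Delta$ multiplies a tensor, in each dimension $n\in J$, by the projection on the column space of $\Delta_{(n)}$.
\item Otherwise fix $a\in J$ with $p=m_a$. Then $(\Pi_\Delta T)_{(a)}=T_{(a)}P$, where $P$ is the projection on the row space of $\Delta_{(a)}$.
\end{enumerate}
In case (b) the range consists of the tensors $\Delta\times_aH$. In both cases $\Pi_\Delta\Delta=\Delta$ and the range of $\Pi_\Delta$ lies in $\T_2$. Define the seminorm
\begin{align*}
\|T\|_W=\max_k\sup_{\Delta\in\T_2}|\ip{\Pi_\Delta W_k}T| .
\end{align*}
It dominates the bias caused by any low-rank error, since
\begin{align}\label{eqn:dominate}
|\ip{W_k}\Delta|=|\ip{\Pi_\Delta W_k}\Delta|\le\|\Delta\|_W\qquad\text{for }\Delta\in\T_2 .
\end{align}
At the same time it is small on noise, because the family of projections has only $O(q)$ parameters.

\begin{algo}[Minimum distance estimator]\label{alg:main}~
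\begin{enumerate}[1.]
\item Compute the weights \eqref{eqn:weights}.
\item For $T\in\T(\mathbf r)$, let $b(T)_k=N^{-1}\ip{W_k}{Y-T}$ and $D(T)=\|Y-X\cdot b(T)-T\|_W$.
\item Choose $\widehat\A\in\T(\mathbf r)$ with $D(\widehat\A)\le\inf_{\T(\mathbf r)}D+1$, and report $\widehat\beta=b(\widehat\A)$.
\end{enumerate}
\end{algo}

A measurable choice in Step 3 is the first admissible element of a fixed countable dense subset of $\T(\mathbf r)$. The next bound is deterministic. It compares $\widehat\beta$ with the infeasible estimator $\beta^*=b(\A)$, for which $\beta^*_k-\beta^0_k=N^{-1}\ip{W_k}\varepsilon$.

\begin{proposition}[Upper bound on the distance to the infeasible estimator]\label{prop:det}
Let the constraints in \eqref{eqn:weights} hold, and put $x=\sum_l\|X_l\|_W$. For every $\A\in\T(\mathbf r)$,
\begin{align*}
(N-x)\|\widehat\beta-\beta^*\|_\infty\le2\|\varepsilon\|_W+2x\|\beta^*-\beta^0\|_\infty+1 .
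\end{align*}
\end{proposition}

The right side does not involve $\A$, which is why factor strength plays no part below.

\subsection{Asymptotic distribution}\label{sect:dist}

\begin{assumption}[Errors]\label{ass:e}
Conditional on $X$, $\varepsilon=B\xi$ is a linear process of order $\nu>4$. In addition, at least one of the following holds.
\begin{enumerate}[(i).]
\item $\E[\exp(t\xi_j)\mid X]\le\exp(Mt^2)$ for all $t$ and $j$.
\item $r_n\le M\log(e+1/\kappa)$ for all $n\in J$.
\end{enumerate}
\end{assumption}

Both $B$ and the distribution of $\xi$ may depend on $X$. Part (ii) covers bounded ranks. Write $w_i\in\R^K$ for the weights in cell $i$, and let
\begin{align*}
\sigma_{ij}=\E[\varepsilon_i\varepsilon_j\mid X],\qquad V=\frac1N\sum_{i,j}\sigma_{ij}w_iw_j' .
\end{align*}

\begin{theorem}[Asymptotic distribution for fixed-effects of any strength]\label{thm:main}
Let Assumptions~\ref{ass:X}--\ref{ass:e} hold, $\A\in\T(\mathbf r)$ and $\kappa\to0$. Then
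\begin{align}\label{eqn:expansion}
\sqrt N(\widehat\beta-\beta^0)=\frac1{\sqrt N}\sum_iw_i\varepsilon_i+O_p(\kappa^\theta)
\end{align}
for every $\theta<1$ under Assumption~\ref{ass:e}.(i), and every $\theta<1-4/\nu$ under Assumption~\ref{ass:e}.(ii). Moreover $V=O_p(1)$, and if $V^{-1}=O_p(1)$ then
\begin{align*}
V^{-1/2}\sqrt N(\widehat\beta-\beta^0)\xrightarrow{d}\mathcal N(0,I_K).
\end{align*}
The condition $V^{-1}=O_p(1)$ holds if the eigenvalues of $(\sigma_{ij})$ are bounded away from zero.
\end{theorem}

With uncorrelated errors of variance $\sigma^2$, Proposition~\ref{prop:weights} gives $V_{kk}\le\sigma^2(\Omega^{-1})_{kk}+o_p(1)$. Each coefficient is then estimated at least as precisely as in Theorem 1 of \citet{freeman}. Under one further condition the limit in Theorem 3 of that paper is recovered exactly.

\begin{assumption}[Approximable means]\label{ass:approx}
For each $k$,
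\begin{align*}
\lim_{s\to\infty}\ \limsup_{N\to\infty}\ \min_{T\in\T(s,\dots,s)}N^{-1}\|\Gamma_k-T\|_F^2=0 .
\end{align*}
\end{assumption}

No rate is imposed. By the Stone--Weierstrass theorem, the assumption holds if the entries of $\Gamma_k$ are $f_k(\varphi^{(1)}_{i_1},\dots,\varphi^{(d)}_{i_d})$ for a fixed continuous function $f_k$ of latent characteristics in a fixed compact set.

\begin{corollary}[Equivalence with the infeasible orthogonal estimator]\label{cor:oracle}
Add Assumption~\ref{ass:approx} to the conditions for \eqref{eqn:expansion}. Writing $\eta_{(i)}\in\R^K$ for the value of $\eta$ in cell $i$,
\begin{align}\label{eqn:oracle}
\sqrt N(\widehat\beta-\beta^0)=\Omega^{-1}\frac1{\sqrt N}\sum_i\eta_{(i)}\varepsilon_i+o_p(1).
\end{align}
If also $\Omega\to\Omega_X$ and $N^{-1}\sum_{i,j}\sigma_{ij}\eta_{(i)}\eta_{(j)}'$ converges in probability to a non-random positive definite $\Sigma$, then $\sqrt N(\widehat\beta-\beta^0)\xrightarrow{d}\mathcal N(0,\Omega_X^{-1}\Sigma\,\Omega_X^{-1})$.
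\end{corollary}

\subsection{Necessity of the rate condition}\label{sect:nec}

Let $\mathcal G$ be the class of models with $K=1$, $|\beta^0|\le1$, $\A\in\T(\mathbf r)$, $\|\A\|_F^2\le\sqrt N$ and $\Gamma_1=\pm\A$, in which all entries of $\eta_1$ and $\varepsilon$ are independent standard normal. These models satisfy Assumptions~\ref{ass:X}--\ref{ass:e}.

\begin{theorem}[Necessary and sufficient condition]\label{thm:converse}
For any sequence of dimensions and rank bounds with $N\to\infty$, the following are equivalent.
\begin{enumerate}[(i).]
\item $\kappa_*\to0$.
\item There are statistics $\widetilde\beta$ and $\widetilde s>0$ such that, along every sequence of models in $\mathcal G$,
\begin{align*}
\widetilde s=O_p(N^{-1/2}),\qquad(\widetilde\beta-\beta^0)/\widetilde s\xrightarrow{d}\mathcal N(0,1).
\end{align*}
\end{enumerate}
\end{theorem}

The boundary is thus the same in the small Gaussian class $\mathcal G$ as under sub-Gaussian errors with unknown correlation and arbitrary means $\Gamma_k$. It cannot be moved by accepting a larger asymptotic variance. The theorem concerns normal $t$-statistics, and does not exclude conservative intervals such as those of \citet{awz}.

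\section{Discussion and Implementation}\label{sect:disc}

\subsection{Special cases}

Order the dimensions so that $N_1\ge\dots\ge N_d$.

\emph{Bounded ranks.} Here $\kappa_*\to0$ if and only if $N_3\to\infty$. Taking $J=\{1,\dots,d\}$ gives $\kappa_J^2\lesssim1/(N_3\cdots N_d)$. Conversely, let $N_3$ be bounded along a subsequence. If $J$ contains both 1 and 2 then $p_Jq_J\ge N_1N_2\gtrsim N$, and otherwise $p_Jq_J\ge g_J\max_{n\in J}m_n\gtrsim N$.

\emph{Unknown ranks.} Take $r_n=\min\{N_n,\lceil\log N_3\rceil\}$. Then $\kappa_*^2\lesssim(\log N_3)^{d+1}/N_3$ and Assumption~\ref{ass:e}.(ii) holds. If the true ranks are bounded and $N_3\to\infty$, inference therefore needs no knowledge of them. \citet{freeman} conjectures that overstating the rank leaves inference valid. This confirms the conjecture for Algorithm~\ref{alg:main}, though not for the weighted-within estimator.

\emph{Growing ranks.} If $N_n=N_1$ and $r_n=r$ for all $n$, then $\kappa_*\to0$ if and only if $r=o(N_1^{(d-1)/(d+1)})$. For $d\ge4$ this allows many more than $\sqrt N$ incidental parameters.

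\emph{Low rank in some dimensions only.} If $r_a$ and $r_b$ are bounded and $N_a$, $N_b$ and $N/(N_aN_b)$ diverge, then $\kappa_{\{a,b\}}\to0$ whatever the other ranks are. One low-rank dimension is not enough. For instance, a cube with $\mathbf r=(1,N_1,N_1)$, one of the designs simulated by \citet{freeman}, has $\kappa_*=1$.

The sampling conditions differ in form from those of \citet{freeman}. That paper assumes eight moments, summable covariances, a spectral norm bound and a central limit theorem. Here the primitive condition is a linear process, and neither set of conditions contains the other.

\subsection{Standard errors}

Let $n\in J$ minimise $r_n/N_n$. Obtain residuals $\widehat\varepsilon$ by removing the leading $r_n$ terms from the singular value decomposition of $(Y-X\cdot\widehat\beta)_{(n)}$. For a non-random symmetric kernel $(\omega_{ij})$, put
\begin{align*}
\widehat V=\frac1N\sum_{i,j}\omega_{ij}\widehat\varepsilon_i\widehat\varepsilon_jw_iw_j' .
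\end{align*}

\begin{proposition}[Variance estimation]\label{prop:se}
Let the conditions for \eqref{eqn:expansion} hold. If $\max_i\sum_j|\omega_{ij}|\le\kappa^{-1/(2d)}$ and $\max_i\sum_j|(1-\omega_{ij})\sigma_{ij}|=o_p(1)$, then $\widehat V-V=o_p(1)$.
\end{proposition}

For uncorrelated errors, $\omega_{ij}=1\{i=j\}$ qualifies. For covariances that are uniformly summable in the distance between cells, so does a truncation kernel with a slowly growing window.

\subsection{Computation}\label{sect:comp}

Algorithm~\ref{alg:main} optimises over low-rank tensors, and no efficient implementation of it is claimed. Appendix~\ref{sect:lift} replaces its two norms with spectral norms of larger matrices. The result is stated for $d=3$, to which larger $d$ reduces by merging dimensions into three groups.

\begin{theorem}[Quasi-polynomial estimator]\label{thm:comp}
Let $d=3$, $\min_nN_n\ge(\log N)^5$, and $r_n\le r$ for a fixed $r$. Let Assumptions~\ref{ass:X}--\ref{ass:e} hold with $J=\{1,2,3\}$, and let $\A\in\T(\mathbf r)$ with $\|\A\|_F^2\le MN$. Algorithm~\ref{alg:lift} uses $K$ semidefinite programs and $O(\log N)$ singular value decompositions, each of size $N^{O(\log^2N)}$. Theorem~\ref{thm:main}, Corollary~\ref{cor:oracle} and Proposition~\ref{prop:se} hold for its output and its weights, with the remainder in \eqref{eqn:expansion} replaced by $O_p(\log\log N/\sqrt{\log N})$.
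\end{theorem}

Polynomial time would require progress on tensor principal component analysis. Suppose an estimator $\widetilde\beta$ satisfies \eqref{eqn:oracle} on the rank-one models in $\mathcal G$. Let $Z=\lambda T+G_1$, with $T$ a unit rank-one tensor and $G_1$ standard normal. Draw an independent copy $G_2$ of $G_1$, and set $X=(Z+G_2)/\sqrt2$ and $Y=(Z-G_2)/\sqrt2$. For $\lambda\le N^{1/4}$ this is a model in $\mathcal G$ with $\beta^0=0$, so
\begin{align*}
N^{-1/2}\ip XY-\sqrt N\,\widetilde\beta=\lambda^2/(2\sqrt N)+o_p(1).
\end{align*}
One statistic would then separate $\lambda=0$ from $\lambda=cN^{1/4}$ for every $c\in(0,1]$. For equal dimensions, the known polynomial-time algorithms at this scale have exponents that diverge as $c\to0$; see \citet{kx} and \citet{li}.

\section{Conclusion}\label{sect:conc}

With three or more dimensions, normal inference on slope coefficients needs neither strong factors, nor the exact rank, nor a model for the mean of the regressors. It is available exactly when $\kappa_*\to0$. Two questions are left open. The first is whether sub-Gaussian tails can be weakened when the ranks grow faster than Assumption~\ref{ass:e}.(ii) allows. The second is how far the running time in Theorem~\ref{thm:comp} can be reduced, since it is too large for routine use.

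\appendix
\numberwithin{equation}{section}

\section{Appendix: Proofs}

Constants $C$ depend only on $d$, $K$, $M$, $\nu$, $\theta$ and on quantities declared fixed.

\subsection{Proofs of main results}

The following elementary bound is used twice. If $\zeta$ has independent mean zero entries with bounded fourth moments, then
\begin{align}\label{eqn:quad}
\operatorname{var}(\zeta'H\zeta)\le C\|H\|_F^2\le C\operatorname{rank}(H)\|H\|^2 .
\end{align}

\begin{proof}[\bf Proof of Proposition~\ref{prop:weights}]
By \eqref{eqn:quad} and $\operatorname{var}\ip{\eta_k}{\Gamma_l}\le CN$,
\begin{align}\label{eqn:lln}
N^{-1}\ip{\eta_k}{\eta_l}=\Omega_{kl}+o_p(1),\qquad N^{-1}\ip{\eta_k}{X_l}=\Omega_{kl}+o_p(1),\qquad\|X_l\|_F=O_p(\sqrt N).
\end{align}
Let $L=h^{-1/2}$. Let $\bar\zeta_j$ be $\zeta_j1\{|\zeta_j|\le L\}$ minus its mean, and put $\bar\eta_k=B_k\bar\zeta$. Then
\begin{align*}
\E\|\bar\eta_k-\eta_k\|_F^2\le CN/L^2,\qquad\|\bar\eta_k\|_\infty\le CL,\qquad\E\|\bar\eta_k\|_\circ\le CL\sqrt p ,
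\end{align*}
the last by Hoeffding's lemma and Lemma~\ref{lem:chain}. Since $L\to\infty$, \eqref{eqn:lln} also holds for $\bar\eta$. So the matrix $\bar\Omega$ with entries $\bar\Omega_{lk}=N^{-1}\ip{X_l}{\bar\eta_k}$ equals $\Omega+o_p(1)$.

When $\bar\Omega$ is invertible, $\sum_l\bar\eta_l(\bar\Omega^{-1})_{lk}$ is feasible in \eqref{eqn:weights}. Its objective value is $(\Omega^{-1})_{kk}+o_p(1)+O_p(h^2L^2)$, and $h^2L^2\to0$. The objective value at $W_k$ is no larger, which gives all three bounds.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:det}]
The tensor $\widehat\A-\A$ lies in $\T_2$ and equals
\begin{align*}
(Y-X\cdot\beta^*-\A)-(Y-X\cdot\widehat\beta-\widehat\A)-X\cdot(\widehat\beta-\beta^*).
\end{align*}
By \eqref{eqn:dominate} and the triangle inequality,
\begin{align*}
N\|\widehat\beta-\beta^*\|_\infty=\max_k|\ip{W_k}{\widehat\A-\A}|\le D(\A)+D(\widehat\A)+x\|\widehat\beta-\beta^*\|_\infty .
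\end{align*}
Now use $D(\widehat\A)\le D(\A)+1$ and $D(\A)\le\|\varepsilon\|_W+x\|\beta^*-\beta^0\|_\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
The weights are functions of $X$, and $\|(\sigma_{ij})\|\le C$. Proposition~\ref{prop:weights} therefore gives $V=O_p(1)$ and $\beta^*-\beta^0=O_p(N^{-1/2})$. Since the range of $\Pi_\Delta$ lies in $\T_2$, $\|\Pi_\Delta W_k\|_F\le\|W_k\|_\circ$. Hence
\begin{align*}
x\le\max_k\|W_k\|_\circ\sum_l\|X_l\|_F=O_p(\sqrt{pN}/h)=O_p(N\kappa/h)=o_p(N).
\end{align*}
Lemma~\ref{lem:noise} and Proposition~\ref{prop:weights} give $\|\varepsilon\|_W=O_p(\sqrt N\kappa^\theta/h)$. By Proposition~\ref{prop:det},
\begin{align*}
\sqrt N\|\widehat\beta-\beta^*\|_\infty=O_p(\kappa^\theta/h+\kappa/h+N^{-1/2}).
\end{align*}
Here $N^{-1/2}\le\kappa$, the factor $1/h$ is logarithmic in $1/\kappa$, and the range of $\theta$ is open. This proves \eqref{eqn:expansion}.

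For a unit vector $c$, write $c'V^{-1/2}N^{-1/2}\sum_iw_i\varepsilon_i=\sum_ja_j\xi_j$. This sum has conditional variance one. The bounds on $B$ give $\sum_ja_j^2=O_p(1)$ and $\sup_j|a_j|=O_p(N^{-1/2}/h)=o_p(1)$. So $\sum_j|a_j|^3=o_p(1)$, and the Berry--Esseen inequality, applied given $X$, yields the normal limit.

Finally, the constraints give $\ip{W\cdot c}{X\cdot c}=N$, so $N^{-1}\|W\cdot c\|_F^2\ge N/\sum_l\|X_l\|_F^2$ for all unit $c$. The last claim follows.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:oracle}]
Let $T$ attain the minimum in Assumption~\ref{ass:approx} for $\Gamma_l$, so that $\|T\|_F\le C\sqrt N$. It is a sum of at most $s^d$ mutually orthogonal rank-one tensors. For fixed $s$ this gives
\begin{align*}
|\ip{W_k}T|\le s^{d/2}\|T\|_F\|W_k\|_\circ=o_p(N).
\end{align*}
Bounding $\ip{W_k}{\Gamma_l-T}$ by Cauchy--Schwarz and letting $s\to\infty$ shows $\ip{W_k}{\Gamma_l}=o_p(N)$. Thus $N^{-1}\ip{W_k}{\eta_l}=1\{k=l\}+o_p(1)$.

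Put $W_k^o=\sum_l\eta_l(\Omega^{-1})_{lk}$. Both $N^{-1}\ip{W_k}{W_k^o}$ and $N^{-1}\|W_k^o\|_F^2$ equal $(\Omega^{-1})_{kk}+o_p(1)$. The first bound of Proposition~\ref{prop:weights} then gives $\|W_k-W_k^o\|_F^2=o_p(N)$. As $W_k-W_k^o$ is a function of $X$, it follows that $\ip{W_k-W_k^o}\varepsilon=o_p(\sqrt N)$, which is \eqref{eqn:oracle}. Under the additional conditions it also follows that $V\to\Omega_X^{-1}\Sigma\,\Omega_X^{-1}$ in probability, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:converse}]
If (i) holds, apply Theorem~\ref{thm:main} with a minimising $J$ and $\widetilde s=\|W_1\|_F/N$. If (i) fails, pass to a subsequence on which $\kappa_*\ge\kappa_0$ for a fixed $\kappa_0>0$. Let $T$, $Z$ and $t_0$ be as in Lemma~\ref{lem:overlap}, and let $0<t\le\min\{t_0,1\}/2$.

\emph{Step 1: a random fixed-effect resembles extra noise.} Let $G$ be a standard normal tensor independent of $T$. Put $\lambda^2=t\sqrt N$ and $\delta=t/\sqrt N$. Let $f_1$ and $f_2$ be the densities of $\lambda T+G$ and $\sqrt{1+\delta}\,G$ with respect to the law of $G$, so that $f_1(z)=\E\exp(\lambda\ip Tz-\lambda^2/2)$. Gaussian integration gives
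\begin{align*}
\E f_1(G)^2=\E e^{tZ},\qquad\E f_1(G)f_2(G)=e^{t^2/2},\qquad\E f_2(G)^2=(1-t^2/N)^{-N/2}.
\end{align*}
Each of these is $1+t^2/2+O(t^4)$ uniformly in $N$, the first by Lemma~\ref{lem:overlap}. Hence $\E(f_1(G)-f_2(G))^2\le Ct^4$, and the two laws are within $Ct^2$ in total variation.

\emph{Step 2: two mixtures with different slopes.} Put $S=\lambda T/\sqrt2$, $u=\delta/2$ and $b=2u/(1+u)$. Define two mixtures of models in $\mathcal G$:
\begin{align*}
P_1:\ X=S+\eta,\quad Y=S+\varepsilon;\qquad\qquad P_2:\ X=S+\eta,\quad Y=bX-S+\varepsilon .
\end{align*}
An orthogonal change of coordinates turns $(S+\eta,\pm S+\varepsilon)$ into $\lambda T+G$ and an independent standard normal tensor. By Step 1, its law is within $Ct^2$ of that of $N$ independent centred normal pairs with variances $1+u$ and covariance $\pm u$. The map $(x,y)\mapsto(x,bx+y)$ sends the pair with covariance $-u$ exactly to the pair with covariance $u$. So $P_1$ and $P_2$ are within $Ct^2$ in total variation, while their slopes differ by $b\ge t/(2\sqrt N)$.

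\emph{Step 3: contradiction.} Suppose (ii) holds. Since it holds along every sequence, it holds uniformly on $\mathcal G$, and hence under mixtures. In particular there is $M_0\ge1$, not depending on $t$, such that eventually $\sqrt N\widetilde s\le M_0$ with probability at least $3/4$ throughout $\mathcal G$. Let $\Phi$ be the standard normal distribution function and $\tau=(\widetilde\beta-b)/\widetilde s$. Then $\E_{P_1}\Phi(\widetilde\beta/\widetilde s)\to1/2$ and $\E_{P_2}\Phi(\tau)\to1/2$.

The difference $\Phi(\widetilde\beta/\widetilde s)-\Phi(\tau)$ is non-negative. It is at least $\Phi'(3)t/(2M_0)$ on the event $\{|\tau|\le2,\ \sqrt N\widetilde s\le M_0\}$, whose $P_2$-probability eventually exceeds $1/2$. Step 2 then implies $\Phi'(3)t/(4M_0)\le Ct^2$, which is false for small $t$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:se}]
Since $\prod_{n'\in J}r_{n'}/N_{n'}=g_J/N\le\kappa^2$, the chosen dimension has $r_n/N_n\le\kappa^{2/d}$. Also $r_nN_n\le\kappa^2N$. Write $Y-X\cdot\widehat\beta=\A+E$, where $\|E-\varepsilon\|_F=O_p(1)$. The removed matrix differs from $\A_{(n)}$ by a matrix of rank at most $2r_n$ and spectral norm at most $2\|E_{(n)}\|$. By Lemma~\ref{lem:birk} and \eqref{eqn:versh},
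\begin{align*}
\|\widehat\varepsilon-\varepsilon\|_F=O_p\big(\sqrt{r_nN_n}+\sqrt{r_nN/N_n}\big)=O_p(\sqrt N\kappa^{1/d}).
\end{align*}
As $\|(\omega_{ij})\|\le\kappa^{-1/(2d)}$, replacing $\widehat\varepsilon$ with $\varepsilon$ changes $\widehat V$ by $O_p(h^{-2}\kappa^{1/(2d)})=o_p(1)$. After this replacement, \eqref{eqn:quad} bounds the conditional standard deviation of each entry by $O_p(N^{-1/2}h^{-2}\kappa^{-1/(2d)})=o_p(1)$. Its conditional mean differs from the corresponding entry of $V$ by at most $\max_i\sum_j|(1-\omega_{ij})\sigma_{ij}|\cdot\max_k\|W_k\|_F^2/N=o_p(1)$.
\end{proof}

\subsection{Supplementary results}

Theorem 1.1 of \citet{v11} states the following. Let $Z$ be a matrix with $n_2$ columns and independent mean zero entries satisfying $\E|Z_{ij}|^{\nu'}\le1$, where $\nu'\in(4,5)$. Let $H$ be non-random with $n_1$ rows and $\|H\|\le1$. Then
\begin{align}\label{eqn:versh}
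\E\|HZ\|\le C(\nu')(\sqrt{n_1}+\sqrt{n_2}).
\end{align}
The first lemma transfers bounds of this kind to linear processes.

\begin{lemma}[Reduction to independent entries]\label{lem:birk}
Let $B\xi$ be a linear process and $f$ a seminorm. Then $\E f(B\xi)\le M\sup\E f(Z)$, where the supremum is over tensors $Z$ whose entries are $0$ or $\pm\xi_j$, with no $j$ used twice.
\end{lemma}

\begin{proof}
Let $\xi$ be finite. The matrix $(|B_{ij}|/M)$ is doubly substochastic, so by the Birkhoff--von Neumann theorem it is a convex combination of partial permutation matrices. Give each of these the signs of $B$ and use convexity of $f$. For countable $\xi$, truncate the sum and pass to the $L^2$ limit.
\end{proof}

\begin{lemma}[Sub-Gaussian noise]\label{lem:chain}
Suppose $\E\exp\ip uZ\le\exp(\sigma^2\|u\|_F^2)$ for all $u$. For every non-random $W$,
\begin{align*}
\E\|Z\|_\circ\le C\sigma\sqrt p,\qquad\E\sup_{\Delta\in\T_2}|\ip{\Pi_\Delta W}Z|\le C\sigma\sqrt q\,\|W\|_\circ .
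\end{align*}
\end{lemma}

\begin{proof}
Any subset of the unit ball of a $D$-dimensional normed space has an $\epsilon$-net of size at most $(1+2/\epsilon)^D$. Let $S$ be the image of such a subset under a $\Lambda$-Lipschitz map into $\R^N$, with $\|u\|_F\le\Lambda$ on $S$. Dudley's entropy inequality \citep[Theorem 8.1.3]{v18} then gives
\begin{align}\label{eqn:dudley}
\E\sup_{u\in S}|\ip uZ|\le C\sigma\Lambda\sqrt D .
\end{align}
A tensor in $\T_4$ of norm at most one is the product of a core with $\|G\|_F\le1$ and matrices $U_n\in\R^{N_n\times4r_n}$, $n\in J$, with $\|U_n\|\le1$. Use the maximum of these norms on the parameters. Then $D\le Cp$ and $\Lambda\le d+1$, which proves the first bound.

For the second bound, take $U_n\in\R^{N_n\times2r_n}$ to be an orthonormal basis of the column space of $\Delta_{(n)}$, padded with zero columns. In case (a), $\Pi_\Delta$ is the Kronecker product of the $U_nU_n'$, $n\in J$, and identity matrices. In case (b), $P=HH'$ with $H=(\bigotimes_{n\ne a}U_n)G$, where $U_n=I$ for $n\notin J$, $\|G\|\le1$, and $G$ has at most $2^dg_J$ entries. In both cases the largest block is absent. So $\Pi_\Delta$ is a $C$-Lipschitz function, in spectral norm, of at most $Cq$ parameters.

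For two projections $\Pi,\widetilde\Pi$ in the family, the range of $\Pi-\widetilde\Pi$ lies in $\T_4$. Therefore
\begin{align*}
\|(\Pi-\widetilde\Pi)W\|_F=\sup_{\|u\|_F\le1}\ip W{(\Pi-\widetilde\Pi)u}\le\|\Pi-\widetilde\Pi\|\,\|W\|_\circ .
\end{align*}
Also $\|\Pi W\|_F\le\|W\|_\circ$. Apply \eqref{eqn:dudley} with $D\le Cq$ and $\Lambda=C\|W\|_\circ$.
\end{proof}

\begin{lemma}[Size of the errors]\label{lem:noise}
Let Assumption~\ref{ass:e} hold, $\kappa\le1$, and $\theta$ be as in Theorem~\ref{thm:main}. If $W$ is a function of $X$, then
\begin{align*}
\E\Big[\sup_{\Delta\in\T_2}|\ip{\Pi_\Delta W}\varepsilon|\ \Big|\ X\Big]\le C\kappa^\theta\sqrt{N/p}\,\|W\|_\circ .
\end{align*}
\end{lemma}

\begin{proof}
Condition on $X$. Since $\sqrt q=\kappa\sqrt{N/p}$, case (i) is Lemma~\ref{lem:chain}. In case (ii), choose $\nu'\in(4,\min\{5,\nu\})$ with $\theta<1-\nu'/\nu$, and put $L=\kappa^{-\nu'/\nu}$. Split each $\xi_j$ into its centred parts on $\{|\xi_j|\le L\}$ and $\{|\xi_j|>L\}$, giving $\varepsilon=\varepsilon^1+\varepsilon^2$. By Lemma~\ref{lem:chain}, $\varepsilon^1$ contributes at most $CL\kappa\sqrt{N/p}\,\|W\|_\circ$. The innovations of $\varepsilon^2$ have $L^{\nu'}$ norm at most $CL^{1-\nu/\nu'}=CL\kappa$.

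Reshape all tensors into $n_0\times(N/n_0)$ matrices. The rows are indexed by the dimensions outside $J$ in case (a), and by dimension $a$ in case (b). With $\bar r=\max_{n\in J}r_n$, we have $p\le\bar r^dn_0$, and $\Pi_\Delta$ is right multiplication by a projection $P$ of rank at most $(2\bar r)^d$. Let the rows of $H$ be an orthonormal basis of the column space of $W$. There are at most $N/n_0$ of them, and
\begin{align*}
|\ip{WP}{\varepsilon^2}|=|\ip{HWP}{H\varepsilon^2}|\le(2\bar r)^{d/2}\|W\|_\circ\|H\varepsilon^2\| .
\end{align*}
Lemma~\ref{lem:birk} and \eqref{eqn:versh} give $\E\|H\varepsilon^2\|\le CL\kappa\sqrt{N/n_0}$. The total is at most $C\bar r^d\kappa^{1-\nu'/\nu}\sqrt{N/p}\,\|W\|_\circ$, and $\bar r$ is logarithmic in $1/\kappa$.
\end{proof}

The last two lemmas construct the random fixed-effect used in Theorem~\ref{thm:converse}. Call $U\in\R^{n\times r}$ \emph{uniform} if it has the invariant distribution on matrices with orthonormal columns.

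\begin{lemma}[Uniform matrices]\label{lem:haar}
Let $U\in\R^{n\times r}$ be uniform and $G\in\R^{n\times r}$ standard normal. There is $s\ge\sqrt{n/3}$ such that $\E f(U)\le\E f(G/s)$ for every non-negative convex $f$. Consequently,
\begin{align}
\E\exp\ip HU&\le\exp\big(3\|H\|_F^2/(2n)\big),\label{eqn:lin}\\
\E\exp\|\Psi\vect U\|_F^2&\le\exp\big(6\|\Psi\|_F^2/n\big)\qquad\text{if }\|\Psi\|^2\le n/12.\label{eqn:sq}
\end{align}
Both bounds also hold with $U'\widetilde U$ in place of $U$, for a fixed $\widetilde U$ with orthonormal columns.
\end{lemma}

\begin{proof}
In the polar decomposition $G=US$, the factor $U$ is uniform and independent of $S=(G'G)^{1/2}$. Invariance gives $\E S=sI$, so $\E[G\mid U]=sU$ and Jensen's inequality applies. Now $\E\tr S^2=nr$ and $\E\tr S^4=nr(n+r+1)\le3n^2r$. H\"older's inequality $(\E\tr S^2)^3\le(\E\tr S)^2\,\E\tr S^4$ gives $s^2\ge n/3$.

The two bounds follow from the normal and chi-square moment generating functions, using $(1-x)^{-1/2}\le e^x$ on $[0,1/2]$. They extend to $U'\widetilde U$ because $G'\widetilde U$ is standard normal.
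\end{proof}

\begin{lemma}[Overlap of two random fixed-effects]\label{lem:overlap}
Let $\kappa_*\ge\kappa_0>0$. There is a random $T\in\T(\mathbf r)$ with $\|T\|_F=1$ and the following property. If $\widetilde T$ is an independent copy, then $Z=\sqrt N\ip T{\widetilde T}$ is symmetric, $\E Z^2=1$ and $\E e^{t_0Z}\le2$, where $t_0>0$ depends only on $d$ and $\kappa_0$.
\end{lemma}

\begin{proof}
Order the dimensions so that $m_1\ge\dots\ge m_d$, and put $g=\prod_nr_n$. Take $T=G\times_1U_1\cdots\times_dU_d$, with independent uniform $U_n\in\R^{N_n\times r_n}$ and an independent core $G$ of unit norm, chosen below. The distribution of $T$ is symmetric. The entries of $U_n$ are uncorrelated with variance $1/N_n$, so $T$ has covariance matrix $I/N$ and $\E Z^2=1$. Put
\begin{align*}
O_n=U_n'\widetilde U_n,\qquad\chi_n=N_n\|O_n\|_F^2/r_n^2 .
\end{align*}
Note that $\|O_n\|\le1$.

\emph{Step 1.} There is $c>0$, depending only on $d$ and $\kappa_0$, such that
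\begin{align}\label{eqn:chi}
\E\exp\Big(c\prod_{n\in S}\chi_n\Big)\le2\qquad\text{for all }S\subset\{2,\dots,d\}.
\end{align}
To see this, first note that $\chi_n\le N_n/r_n$. Next, the $k$th moment of a chi-square variable with $r_n^2$ degrees of freedom is at most $(r_n^2+2k)^k$. With Lemma~\ref{lem:haar}, these facts give
\begin{align*}
(\E\chi_n^k)^{1/k}\le9\ \text{ if }k\le r_n^2,\qquad(\E\chi_n^k)^{1/k}\le9\min\{m_n,k\}/r_n^2\ \text{ if }k>r_n^2 .
\end{align*}
Let $I=\{n\in S:k>r_n^2\}$. If $I$ is empty, the product of the $\chi_n$ has $L^k$ norm at most $9^d$. Otherwise let $a\in I$ maximise $m_n$. As $1\notin I$, we have $g_I\ge N_1\prod_{n>1}r_n\ge m_1\ge m_a$. The two largest blocks for $I$ are therefore $g_I$ and $m_a$, and $g_Im_a\ge\kappa_0^2N$. By independence,
\begin{align*}
\Big(\E\prod_{n\in S}\chi_n^k\Big)^{1/k}\le9^d\frac k{m_a}\prod_{n\in I}\frac{N_n}{r_n}=9^d\frac{kN}{m_ag_I}\le\frac{9^dk}{\kappa_0^2}.
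\end{align*}
Summing the exponential series gives \eqref{eqn:chi}.

The set $J=\{1,\dots,d\}$ shows that $m_1g\ge\kappa_0^2N$ or $m_1m_2\ge\kappa_0^2N$. The next two steps treat these cases by integrating out the two blocks concerned.

\emph{Step 2: the case $m_1g\ge\kappa_0^2N$.} Let $\rho=g/r_1\ge r_1$. Take $G_{(1)}=H'/\sqrt{r_1}$ with $H\in\R^{\rho\times r_1}$ uniform. With $O=\bigotimes_{n>1}O_n$,
\begin{align*}
\ip T{\widetilde T}=r_1^{-1}\ip{O_1}{H'O\widetilde H}.
\end{align*}
Put $\alpha=3t^2N/(2N_1r_1^2)$. Then $\alpha/\rho=3t^2N/(2m_1g)\le1/72$ for small $t$. Apply \eqref{eqn:lin} to $O_1$, then \eqref{eqn:sq} to $H$, and then \eqref{eqn:sq} to $\widetilde H$. The two quadratic forms have norms at most $\alpha$ and $6\alpha r_1/\rho$, both of which are at most $\rho/12$. Hence
\begin{align*}
\E e^{tZ}&\le\E\exp\big(\alpha\|H'O\widetilde H\|_F^2\big)\le\E\exp\Big(\frac{6\alpha r_1}\rho\|O\widetilde H\|_F^2\Big)\\
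&\le\E\exp\Big(\frac{36\alpha r_1^2}{\rho^2}\|O\|_F^2\Big)=\E\exp\Big(54t^2\prod_{n>1}\chi_n\Big).
\end{align*}
This is at most 2 for small $t$, by \eqref{eqn:chi}.

\emph{Step 3: the case $m_1m_2\ge\kappa_0^2N$.} Now let $\rho=\prod_{n\ge3}r_n$ and $N'=N/(N_1N_2)$, so that $\rho\le N'\le r_1r_2/\kappa_0^2$. View the core as an $r_1\times r_2\times\rho$ array. Each of $r_1^2$, $r_2^2$ and $\rho^2$ is at most $Cg$. Apply \eqref{eqn:versh} and Markov's inequality to an array of independent signs divided by $\sqrt g$. This shows that there is a non-random core of unit norm with
\begin{align*}
\|G_{(1)}\|^2\le C/r_1,\qquad\|G_{(2)}\|^2\le C/r_2,\qquad\|G_{(3)}\|^2\le C/\rho .
\end{align*}
Use this core, and put $O=\bigotimes_{n\ge3}O_n$. Then
\begin{align*}
\ip T{\widetilde T}=\ip{G\times_1O_1'}{G\times_2O_2\times_3O}=(\vect O_1)'\Psi\vect O_2 ,
\end{align*}
where $\Psi$ depends only on $O$. Cauchy--Schwarz, applied to the middle expression with arbitrary matrices in place of $O_1$ and $O_2$, gives $\|\Psi\|^2\le\|G_{(1)}\|^2\|G_{(2)}\|^2\le C/(r_1r_2)$. The entries of $\Psi$ are a rearrangement of those of $G_{(3)}'OG_{(3)}$, so $\|\Psi\|_F\le C\|O\|_F/\rho$.

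Apply \eqref{eqn:lin} to $O_1$ and then \eqref{eqn:sq} to $O_2$. The latter is allowed for small $t$ because $N'\|\Psi\|^2\le C$. The result is
\begin{align*}
\E e^{tZ}\le\E\exp\Big(\tfrac32t^2N_2N'\|\Psi\vect O_2\|_F^2\Big)\le\E\exp\big(9t^2N'\|\Psi\|_F^2\big)\le\E\exp\Big(Ct^2\prod_{n\ge3}\chi_n\Big),
\end{align*}
and \eqref{eqn:chi} completes the proof.
\end{proof}

\section{Lifted Spectral Estimator}\label{sect:lift}

This appendix proves Theorem~\ref{thm:comp}. Lifting a tensor to a matrix on symmetric powers is due to \citet{wem} and \citet{hastings}, and sums of Kronecker products of slices are used by \citet{hsss}.

Let $N_1\ge N_2\ge N_3$, $\ell=\lceil\log^2N\rceil$ and $h=1/\log\log N$. In this appendix $T_i$ denotes the $i$th $N_2\times N_3$ slice of $T$. For $n=2,3$ and $a\le N_n$, let $c_{n,a}$ map a symmetric tensor $x\in(\R^{N_n})^{\otimes(\ell-1)}$ to the symmetrisation of $e_a\otimes x$. Its adjoint contracts the first index of a symmetric tensor against $e_a$. Writing the symmetrisation as an average over the $\ell$ positions of $e_a$ gives
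\begin{align}\label{eqn:ccr}
\sum_ac_{n,a}c_{n,a}'=I,\qquad\sum_ac_{n,a}'c_{n,a}=s_nI,\qquad s_n=\frac{N_n+\ell-1}\ell .
\end{align}
For an $N_2\times N_3$ matrix $H$ and tensors $T,W$, define
\begin{align*}
\Lc(H)=\sum_{a,b}H_{ab}\,c_{2,a}\otimes c_{3,b}',\qquad\Kc_W(T)=\sum_i\Lc(T_i)\otimes\Lc(W_i)' .
\end{align*}
These matrices have at most $N^{2\ell}$ rows and columns. Define a norm by
\begin{align*}
\|W\|_\ell^2=\max\Big\{\frac{\|\sum_i\Lc(W_i)'\Lc(W_i)\|}{N_1s_2},\ \frac{\|\sum_i\Lc(W_i)\Lc(W_i)'\|}{N_1s_3},\ \frac{\max_i\|W_i\|^2}{N_2}\Big\}.
\end{align*}
It is a maximum of spectral norms of linear images of $W$, so it is semidefinite representable.

\begin{algo}[Lifted spectral estimator]\label{alg:lift}~
\begin{enumerate}[1.]
\item Compute weights $W^1,\dots,W^K$ from \eqref{eqn:weights}, with $\|W\|_\ell^2$ in place of $\|W\|_\circ^2/p$. Define $b(\cdot)$ with these weights, put $[T]=\max_k\|\Kc_{W^k}(T)\|$, and set $\beta=b(0)$.
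\item For each $n=2,3$, start from $R=Y-X\cdot\beta$ and repeat the following $r$ times, stopping if $[R]=0$.
\begin{enumerate}[(i).]
\item Find $k$ and unit vectors $x,y$ with $y'\Kc_{W^k}(R)x=[R]$. Define the tensor $Z$ by $\ip ZT=y'\Kc_{W^k}(T)x$.
\item Let $u$ be a leading left singular vector of $R_{(n)}Z_{(n)}'$, and replace $R$ with $R\times_n(I-uu')$.
\end{enumerate}
Let $P_n$ be the projection on the span of the vectors $u$ obtained.
\item Put $\widehat\A=(Y-X\cdot\beta)\times_2P_2\times_3P_3$ and replace $\beta$ with $b(\widehat\A)$.
\item Perform Steps 2--3 a total of $\lceil\log N\rceil$ times and report the last $\beta$.
\end{enumerate}
\end{algo}

\begin{lemma}[Properties of the lift]\label{lem:lift}~
\begin{enumerate}[(i).]
\item $\|\Lc(H)\|\le\|H\|$.
\item $[T\times_nH]\le\|H\|\,[T]$ for $n=2,3$ and square $H$.
\item $|\ip{W^k}\Delta|\le4r^2[\Delta]$ if $\Delta_{(2)}$ and $\Delta_{(3)}$ have rank at most $2r$.
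\item $[T]\le\sqrt{N/N_2}\,\max_k\|W^k\|_\ell\,\|T\|_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Write $\Lc(H)=F_2(H\otimes I)F_3'$, where $F_2$ and $F_3$ are the block rows formed from the $c_{2,a}\otimes I$ and the $I\otimes c_{3,b}$. By \eqref{eqn:ccr}, $F_nF_n'=I$.

(ii). For orthogonal $H$, the operation multiplies every $\Lc(T_i)$ on both sides by orthogonal matrices built from tensor powers of $H$. This leaves $[T]$ unchanged. Every contraction is a convex combination of orthogonal matrices.

(iii). For unit $v,w$, put $x=v^{\otimes(\ell-1)}\otimes w^{\otimes\ell}$ and $y=v^{\otimes\ell}\otimes w^{\otimes(\ell-1)}$. Then $y'\Lc(H)x=v'Hw$, so
\begin{align*}
\Big|\sum_i(v'\Delta_iw)(v'W^k_iw)\Big|=|(y\otimes x)'\Kc_{W^k}(\Delta)(x\otimes y)|\le[\Delta].
\end{align*}
Sum over $v$ and $w$ in orthonormal bases of the column spaces of $\Delta_{(2)}$ and $\Delta_{(3)}$.

(iv). Factor $\Kc_W(T)$ as the block row of the $\Lc(T_i)\otimes I$ times the block column of the $I\otimes\Lc(W_i)'$. Their squared norms are at most $\|T\|_F^2$ and $N_1s_3\|W\|_\ell^2$, and $s_3\le N_3$.
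\end{proof}

\begin{lemma}[Deflation without a spectral gap]\label{lem:defl}
If $Y-X\cdot\beta=\A+E$, then Steps 2--3 give $[\widehat\A-\A]\le(1+2(4r)^r)[E]$.
\end{lemma}

\begin{proof}
Consider one pass of Step 2, applied to $R=A+F$ with $\operatorname{rank}A_{(n)}\le j$ and $1\le j\le r$. Put $\tau=[F]$, and let $Q_u=I-uu'/(u'u)$. We claim that $R\times_nQ_u=A^++F^+$, with $\operatorname{rank}A^+_{(n)}\le j-1$ and $[F^+]\le4r\tau$.

If $[R]\le4r\tau$, take $A^+=0$ and use Lemma~\ref{lem:lift}.(ii). Otherwise let $H=R_{(n)}Z_{(n)}'$. For every square matrix $Q$,
\begin{align}\label{eqn:dual}
|\tr(QF_{(n)}Z_{(n)}')|=|\ip Z{F\times_nQ}|\le\|Q\|\tau .
\end{align}
Split $[R]=\tr H$ over the column space of $A_{(n)}$ and its orthogonal complement. By \eqref{eqn:dual}, $[R]\le r\|H\|+\tau$. Thus $\|H\|\ge3[R]/(4r)>\tau$.

Let $Hv=\|H\|u$ with $v$ a unit vector, and put $a=A_{(n)}Z_{(n)}'v$. By \eqref{eqn:dual}, $a$ is within distance $\tau$ of $\|H\|u$. So $a\ne0$ and $\|Q_u-Q_a\|\le\tau/\|H\|$. Since $a$ lies in the column space of $A_{(n)}$, the tensor $A^+=A\times_nQ_a$ has rank at most $j-1$ in dimension $n$. The remainder $F^+=R\times_n(Q_u-Q_a)+F\times_nQ_a$ satisfies $[F^+]\le4r\tau/3+\tau\le4r\tau$. This proves the claim.

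Each $u$ lies in the column space of the current $R_{(n)}$, so successive vectors $u$ are orthogonal. Applying the claim $r$ times gives $[(\A+E)\times_n(I-P_n)]\le(4r)^r[E]$ for $n=2,3$. Finally,
\begin{align*}
\A+E-\widehat\A=(\A+E)\times_2(I-P_2)+(\A+E)\times_3(I-P_3)\times_2P_2 ,
\end{align*}
and Lemma~\ref{lem:lift}.(ii) gives the result.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:comp}]
Two inequalities from \citet[Theorems I and 5.1]{tropp} are used. Let $S=\sum_jS_j$ be a sum of independent matrices with at most $D\ge2$ rows and columns. For mean zero summands, and for positive semidefinite summands, respectively,
\begin{align}
\E\|S\|&\le C\sqrt{\log D}\,\max\{\|\E SS'\|,\|\E S'S\|\}^{1/2}+C\log D\,\big(\E\max_j\|S_j\|^2\big)^{1/2},\label{eqn:t1}\\
\E\|S\|&\le2\|\E S\|+C\log D\ \E\max_j\|S_j\| .\label{eqn:t2}
\end{align}
Here $\log D\le C\ell\log N\le Cs_3$, because $N_3\ge(\log N)^5$.

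\emph{Weights.} Let $Z$ have independent mean zero entries bounded by $2L$. The sub-Gaussian norm bound \citep[Theorem 4.4.5]{v18} and a union bound give $\E\max_i\|Z_i\|^2\le CL^2(N_2+\log N_1)\le CL^2N_2$. By \eqref{eqn:ccr},
\begin{align*}
\E\,\Lc(Z_i)'\Lc(Z_i)\preceq4L^2s_2I,\qquad\E\,\Lc(Z_i)\Lc(Z_i)'\preceq4L^2s_3I .
\end{align*}
Then \eqref{eqn:t2} and Lemma~\ref{lem:lift}.(i) give $\E\|Z\|_\ell\le CL$. By Lemma~\ref{lem:birk}, the same bound holds for the tensors $\bar\eta_k$ in the proof of Proposition~\ref{prop:weights}. That proof now gives the same bounds on $\|W^k\|_F$ and $\|W^k\|_\infty$, together with $\|W^k\|_\ell=O_p(1/h)$.

\emph{Errors.} Fix $W$, and let $Z$ have independent mean zero entries with $\nu$th moments at most $M$. Then $\Kc_W(Z)=\sum_{i,a,b}Z_{iab}\Lc(e_ae_b')\otimes\Lc(W_i)'$. By \eqref{eqn:ccr}, both variance terms in \eqref{eqn:t1} are at most $CN_1s_2s_3\|W\|_\ell^2\le CN\|W\|_\ell^2/\ell^2$. Each summand has norm at most $|Z_{iab}|\sqrt{N_2}\|W\|_\ell$, and $N_2\le\sqrt N$. Hence
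\begin{align*}
\E\|\Kc_W(Z)\|\le C\|W\|_\ell\Big(\sqrt{N\log N/\ell}+N^{1/\nu+1/4}\,\ell\log N\Big)\le C\|W\|_\ell\sqrt{N/\log N}.
\end{align*}
Lemma~\ref{lem:birk}, applied given $X$, yields $[\varepsilon]=O_p(h^{-1}\sqrt{N/\log N})$.

\emph{Iteration.} Let $\beta^{(j)}$ be the $j$th iterate, $\beta^*=b(\A)$ and $x=\sum_l[X_l]$. By Lemma~\ref{lem:lift}.(iv), $x/N=O_p(h^{-1}N_2^{-1/2})=o_p(1)$. Lemmas~\ref{lem:lift}.(iii) and \ref{lem:defl} give
\begin{align*}
N\|\beta^{(j)}-\beta^*\|_\infty\le C\big([\varepsilon]+x\|\beta^*-\beta^0\|_\infty+x\|\beta^{(j-1)}-\beta^*\|_\infty\big).
\end{align*}
With probability approaching one $Cx/N\le1/e$. Also $\beta^{(0)}-\beta^*=O_p(1)$, since $\|\A\|_F^2\le MN$. After $\lceil\log N\rceil$ iterations, therefore,
\begin{align*}
\sqrt N\|\beta^{(j)}-\beta^*\|_\infty=O_p\big(h^{-1}(\log N)^{-1/2}\big),
\end{align*}
which is the stated expansion.

The proofs of the normal limit and of Proposition~\ref{prop:se} use only the bounds on $\|W^k\|_F$ and $\|W^k\|_\infty$, and $1/h\lesssim\log(1/\kappa)$. The last holds because $\kappa^2\lesssim1/N_3\le(\log N)^{-5}$. The proof of Corollary~\ref{cor:oracle} needs in addition that $\ip{W^k}T=o_p(\sqrt N)$ uniformly over unit rank-one $T$. This follows from Lemma~\ref{lem:lift}.(iii)--(iv).
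\end{proof}

\begin{thebibliography}{99}
\setlength{\itemsep}{1pt}

\bibitem[Armstrong et~al.(2025)]{awz}
Armstrong, T.~B., M.~Weidner, and A.~Zeleneev (2025). Robust estimation and inference in panels with interactive fixed effects. arXiv:2210.06639.

\bibitem[Bai(2009)]{bai}
Bai, J. (2009). Panel data models with interactive fixed effects. \emph{Econometrica} 77, 1229--1279.

\bibitem[Chen and Freeman(2026)]{cf}
Chen, K. and H.~Freeman (2026). Linear regression with common unobserved heterogeneity. arXiv:2610.25589.

\bibitem[Freeman(2022)]{freeman}
Freeman, H. (2022). Linear multidimensional regression with interactive fixed-effects. arXiv:2209.11691, revised version.

\bibitem[Freeman and Kristensen(2026)]{fk}
Freeman, H. and D.~Kristensen (2026). Inference on linear regressions with two-way unobserved heterogeneity. arXiv:2605.06491.

\bibitem[Hastings(2020)]{hastings}
Hastings, M.~B. (2020). Classical and quantum algorithms for tensor principal component analysis. \emph{Quantum} 4, 237.

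\bibitem[Hopkins et~al.(2016)]{hsss}
Hopkins, S.~B., T.~Schramm, J.~Shi, and D.~Steurer (2016). Fast spectral algorithms from sum-of-squares proofs: tensor decomposition and planted sparse vectors. In \emph{Proceedings of STOC}.

\bibitem[Javanmard and Montanari(2014)]{jm}
Javanmard, A. and A.~Montanari (2014). Confidence intervals and hypothesis testing for high-dimensional regression. \emph{Journal of Machine Learning Research} 15, 2869--2909.

\bibitem[Kothari and Xu(2025)]{kx}
Kothari, P.~K. and J.~Xu (2025). Smooth trade-off for tensor PCA via sharp bounds for Kikuchi matrices. arXiv:2510.03061.

\bibitem[Li(2025)]{li}
Li, Z. (2025). A smooth computational transition in tensor PCA. arXiv:2509.09904.

\bibitem[Moon and Weidner(2015)]{mw}
Moon, H.~R. and M.~Weidner (2015). Linear regression for panel with unknown number of factors as interactive fixed effects. \emph{Econometrica} 83, 1543--1579.

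\bibitem[Perry et~al.(2016)]{pwb}
Perry, A., A.~S. Wein, and A.~S. Bandeira (2016). Statistical limits of spiked tensor models. arXiv:1612.07728.

\bibitem[Tropp(2016)]{tropp}
Tropp, J.~A. (2016). The expected norm of a sum of independent random matrices: an elementary approach. In \emph{High Dimensional Probability VII}. Birkh\"auser. Theorem numbers follow arXiv:1506.04711.

\bibitem[Vershynin(2011)]{v11}
Vershynin, R. (2011). Spectral norm of products of random and deterministic matrices. \emph{Probability Theory and Related Fields} 150, 471--509.

\bibitem[Vershynin(2018)]{v18}
Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.

\bibitem[Wein et~al.(2019)]{wem}
Wein, A.~S., A.~El~Alaoui, and C.~Moore (2019). The Kikuchi hierarchy and tensor PCA. arXiv:1904.03858.

\bibitem[Zhu(2019)]{zhu}
Zhu, Y. (2019). How well can we learn large factor models without assuming strong factors? Working paper.

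\end{thebibliography}

\end{document}
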